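# Counterexamples to the conjectures of Berger and Eisenbud–Mazur

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a singular reduced curve whose module of Kähler differentials is torsion-free. This disproves Berger's conjecture, and the same example disproves the Artinian Berger conjecture. Over every field of characteristic zero we also construct a prime ideal $\mathfrak P$ of a power series ring with $\mathfrak P^{(2)}\not\subset\mathfrak m\mathfrak P$. This disproves the Eisenbud–Mazur conjecture. Both constructions start from a union of lines indexed by subspaces of a vector space over $\mathbb F_2$, and bend some of the lines into parabolas. No computer calculation is used.

## 1. Introduction

We study two conjectures on the differentials of a singularity. For graded rings in characteristic zero, both follow from the existence of the Euler derivation. We show that both fail in general.

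### Berger's conjecture

Let $(R,\mathfrak m)$ be a reduced curve singularity over a perfect field $k$. Let $\Omega_R$ be its module of Kähler differentials (the universally finite one if $R$ is complete). The conjecture, which goes back to Berger's 1963 paper [Be1], says that $\Omega_R$ is torsion-free only if $R$ is regular. See [Be2] for a survey.

In characteristic zero it is known in the following cases, among others:

- quasi-homogeneous curves [Sc], smoothable curves [Ba], and curves in the linkage class of a complete intersection [HW];
- domains with $\mathfrak m^4$ contained in a minimal reduction of $\mathfrak m$ [Gü];
- curves whose conductor contains $\mathfrak m^3$ [CGW].

Further cases appear in [Ma, HMM, MM].

Cortiñas, Geller and Weibel [CGW] also proposed the *Artinian Berger conjecture*. In characteristic zero it says that if a finite-dimensional algebra $A$ is not a principal ideal algebra, then some nonzero element of $\Omega_A$ dies in $\Omega_B$ for every map from $A$ to a finite-dimensional principal ideal algebra $B$. It is known when $\mathfrak m_A^3=0$ [CGW] and when $A$ is standard graded [CK].

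**Theorem A.** *Let $k$ be a field of characteristic different from $2$. There is a complete reduced one-dimensional local $k$-algebra $(R,\mathfrak m)$, with residue field $k$, smooth branches and embedding dimension $2^{16}$, such that:*

1. *$\Omega_R$ is torsion-free.*
2. *The conductor of $R$ contains $\mathfrak m^4$.*
3. *$A=R/\mathfrak m^4$ is a subalgebra of $B=(k[t]/t^4)^r$ for some $r$, and $\Omega_A\to\Omega_B$ is injective.*
4. *If $k$ is infinite, $R$ is the completed local ring at the only singular point of an integral affine rational curve $C$, and $\Omega_C$ is torsion-free.*

So both forms of Berger's conjecture are false, and the exponent $3$ in the two theorems of [CGW] is optimal.

### The Eisenbud–Mazur conjecture

Eisenbud and Mazur [EM] conjectured that $I^{(2)}\subset\mathfrak mI$ for every radical ideal $I$ of a localized polynomial ring over a field of characteristic zero. The conjecture is also commonly stated for prime ideals of $\mathbb C[[x_1,\dots,x_n]]$. See [DDGHN, §2.3] for a survey.

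Its motivation is the notion of an *evolution*, which arose in connection with Wiles's work on Fermat's Last Theorem. An evolution of a local $k$-algebra $R$, essentially of finite type, is a surjection $R'\to R$ of such algebras for which $\Omega_{R'}\otimes_{R'}R\to\Omega_R$ is an isomorphism. By [EM], the conjecture says that every evolution of a reduced $R$ is an isomorphism.

The conjecture is known for quasi-homogeneous, licci and almost complete intersection ideals [EM], and in further cases [Hü, HH, Mo]. Counterexamples were known in positive characteristic (Kunz, see [EM]) and in mixed characteristic [KR].

**Theorem B.** *Let $k$ be a field of characteristic zero. In each statement, $\mathfrak m$ is the ideal of the origin.*

1. *There is an explicit union of $175$ lines and $18$ parabolas through the origin of $\mathbb A^{43}$ whose ideal $I\subset k[[x_1,\dots,x_{43}]]$ satisfies $I^{(2)}\not\subset\mathfrak mI$.*
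2. *For some $n$ there is a prime ideal $\mathfrak P\subset k[[x_1,\dots,x_n]]$ of dimension one with $\mathfrak P^{(2)}\not\subset\mathfrak m\mathfrak P$. The same holds in $k[x_1,\dots,x_n]_{\mathfrak m}$. In particular, a local ring of some integral curve has a nontrivial evolution.*
3. *There is a polynomial $f$ in $43$ variables with an isolated critical point at the origin, and with $f(0)=0$, such that $f\notin\mathfrak m\cdot\overline{\operatorname{Jac}(f)}$ in the power series ring. The bar denotes integral closure.*

### The method

The starting point was Korell's study [Ko] of the endomorphism ring $\mathfrak m:\mathfrak m$ of a curve singularity with several branches, although its results are not needed below. We work with curves for which $(\mathfrak m:\mathfrak m)/R$ is very large.

The main tool is Lemma 2.1. It gives a system of quadrics with many solutions, on which, in characteristic zero, every homogeneous $1$-form of degree at least three is exact. For Theorem A, the only possible source of torsion is then the forms $x\,dy-y\,dx$. We bend the lines so that the primitives of these forms become linearly independent in $(\mathfrak m:\mathfrak m)/R$. For Theorem B, the lemma lets us correct a cubic to a function that is critical along the bent curve.

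## 2. A system of quadrics

Throughout, $\operatorname{char}k\neq2$. Let $E$ be a finite vector space over $\mathbb F_2$, and let $\Sigma\subset E$ be a subset containing $0$. Put
$$P=k[[x_v:v\in\Sigma]],\qquad x_v=0\ \text{ for } v\in E\setminus\Sigma .$$
Let $\mathfrak n$ be the maximal ideal of $P$. Write $P_j$ for the homogeneous polynomials of degree $j$, and $h_j$ for the degree $j$ part of $h\in P$. Set
$$\Omega=\bigoplus_{v\in\Sigma}P\,dx_v,\qquad \Omega_j=\bigoplus_{v\in\Sigma}P_{j-1}\,dx_v,\qquad \Omega_{\ge j}=\mathfrak n^{j-1}\Omega .$$
For an ideal $K\subset P$, the sum $K\Omega+dK$ is a submodule, and $\Omega_{P/K}=\Omega/(K\Omega+dK)$. Every submodule of $\Omega$ is $\mathfrak n$-adically closed.

Let $J\subset P$ be generated by the quadrics
$$q_{u,v}=x_u(x_v-x_{u+v})\qquad(u,v\in E),$$
and put $N=J\Omega+dJ$.

**Lemma 2.1.** *Fix $j\ge3$. The class of $x_{v_1}\cdots x_{v_{j-1}}\,dx_{v_j}$ modulo $N$ depends only on the subspace $\langle v_1,\dots,v_j\rangle$ of $E$.*

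*Proof.* Fix $u\in E$ and write $\delta_v=x_v-x_{u+v}$. Since $x_u\delta_v\in J$, we have
$$\delta_v\,dx_u+x_u\,d\delta_v\in N. \tag{2.1}$$
Multiplying by $\delta_z$ gives $\delta_z\delta_v\,dx_u\in N$ for all $z,v\in E$.

Modulo $J$ we have
$$x_z\delta_{z+v}\equiv x_z\delta_v,\qquad x_{z+u}\delta_{z+v}\equiv-x_{z+u}\delta_v .$$
Hence $\delta_z(\delta_v+\delta_{z+v})\equiv2x_z\delta_v$. It follows that $x_z\delta_v\,dx_u\in N$, and then $x_zx_u\,d\delta_v\in N$ by (2.1). That is,
$$x_zx_v\,dx_u\equiv x_zx_{u+v}\,dx_u,\qquad x_zx_u\,dx_v\equiv x_zx_u\,dx_{u+v}\pmod N .$$

Together with the relations $q_{u,v}$, this shows that the class in question is unchanged when any $v_i$ is replaced by $v_i+v_l$ with $l\ne i$. These operations generate $\mathrm{GL}_j(\mathbb F_2)$. This group acts transitively on the $j$-tuples spanning a given subspace. ∎

In particular, for $j\geq 3$,
$$d(x_{v_1}\cdots x_{v_j})\equiv j\,x_{v_1}\cdots x_{v_{j-1}}\,dx_{v_j}\pmod N. \tag{2.2}$$
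Since $J$ is homogeneous, we obtain
$$\Omega_j=dP_j+(J\Omega\cap\Omega_j)\qquad\text{if } j\ge3\text{ and }\operatorname{char}k=0. \tag{2.3}$$

### Points

For a subspace $G$ of $E$ contained in $\Sigma$, let $p_G\in k^\Sigma$ be its indicator vector. Every $q_{u,v}$ vanishes at $p_G$.

Let $X$ be a set of such subspaces, and let $k^X$ be the algebra of functions on $X$. For a subspace $F\subset E$, define $y_F\in k^X$ by $y_F(G)=1$ if $F\subset G$, and $y_F(G)=0$ otherwise. Write $y_v=y_{\langle v\rangle}$. Then
$$y_v(G)=x_v(p_G),\qquad y_0=1,\qquad y_Fy_{F'}=y_{F+F'} .$$
This is the multiplication rule of the Möbius algebra of a lattice [Gr].

Let $A_j\subset k^X$ be the space of functions $G\mapsto h(p_G)$ with $h\in P_j$. It is spanned by the $y_F$ with $\dim F\le j$.

Suppose that $X$ is closed under taking subspaces. Then $y_F=0$ for $F\notin X$. Moreover, the $y_F$ with $F\in X$ form a basis of $k^X$, because the matrix $(y_F(G))$ is unitriangular.

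### Curves

Given functions $w_v\in k^X$ for $v\in\Sigma$, define
$$\varphi:P\to k^X[[t]],\qquad x_v\mapsto y_vt+w_vt^2,\qquad I=\ker\varphi .$$
Then $I$ is the radical ideal of the union of the smooth branches
$$\gamma_G(t)=t\,p_G+t^2w(G),\qquad w(G)=(w_v(G))_{v\in\Sigma},\qquad G\in X .$$
Successive approximation shows:
$$\text{if }A_e=k^X,\text{ then }\varphi(\mathfrak n^j)=t^jk^X[[t]]\text{ for all }j\ge e. \tag{2.4}$$

We say that $h\in P_j$ *lifts* if $h\in I+\mathfrak n^{j+1}$. Put $M=I\Omega+dI$. If all the $q_{u,v}$ lift, then replacing them by their lifts gives
$$J\Omega\cap\Omega_j\subset I\Omega+\Omega_{\ge j+1},\qquad N\cap\Omega_j\subset M+\Omega_{\ge j+1}. \tag{2.5}$$

## 3. Proof of Theorem A

In this section $\Sigma=E=\mathbb F_2^{16}$ and $n=|E|=2^{16}$. Fix a total order on $E$.

### The branches

**Lemma 3.1.** *There are $4$-dimensional subspaces $W_{ab}\subset E$, one for each pair $a<b$ in $E$, such that $a,b\in W_{ab}$ and $\dim(W_{ab}\cap W_{a'b'})\le2$ whenever $(a,b)\ne(a',b')$.*

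*Proof.* We use Haxell's theorem [Ha]: if the vertices of a finite graph of maximum degree at most $\Delta$ are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.

Take as vertices the triples $(a,b,W)$, where $a<b$ and $W$ is a $4$-dimensional subspace containing $a$ and $b$. Partition them according to $(a,b)$. Join two distinct vertices if their subspaces meet in dimension at least $3$.

A $4$-dimensional subspace has $15$ hyperplanes, and each lies in $n/8-1$ subspaces of dimension $4$. Each of those contains $120$ pairs. So every degree is at most $15\cdot(n/8)\cdot120=225n$.

A $2$-dimensional subspace lies in $(n-4)(n-8)/96$ subspaces of dimension $4$, so every class has at least this size. For $n=2^{16}$ this number exceeds $450n$. ∎

Let $X$ consist of all subspaces of dimension at most $3$, together with the $W_{ab}$. It is closed under taking subspaces. Hence $A_4=k^X$, and the classes of the $y_{W_{ab}}$ form a basis of $k^X/A_3$.

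**Lemma 3.2.** *There are $w_v\in k^X$, for $v\in E$, such that modulo $A_3$*
$$y_aw_b\equiv y_{W_{ab}},\qquad y_bw_a\equiv-y_{W_{ab}}\quad(a<b),\qquad y_aw_a\equiv0 .$$

*Proof.* Let $W$ be one of the $W_{ab}$, and let $H$ be a hyperplane of $W$. Consider $y_vy_H=y_{H+\langle v\rangle}$.

- If $v\in H$, it lies in $A_3$.
- If $v\in W\setminus H$, it equals $y_W$.
- If $v\notin W$, it is zero, because $W$ is the only $4$-dimensional member of $X$ containing $H$.

Also, $y_vy_W$ equals $y_W$ for $v\in W$ and is zero otherwise.

Let $\chi_H:W\to\{\pm1\}$ be the character with kernel $H$. Then $y_v(y_W-2y_H)\equiv\chi_H(v)\,y_W$ for $v\in W$. For $u\in W$ put
$$\varepsilon_{W,u}=\frac1{16}\Big(y_W+\sum_H\chi_H(u)\,(y_W-2y_H)\Big).$$
By orthogonality of characters, $y_v\varepsilon_{W,u}$ is congruent to $y_W$ if $v=u$, and to $0$ for every other $v\in E$. Now take
$$w_b=\sum_{a<b}\varepsilon_{W_{ab},a}-\sum_{c>b}\varepsilon_{W_{bc},c}.\qquad∎$$

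Use these $w_v$ to define $\varphi$, and put $R=\varphi(P)\cong P/I$ and $\overline R=k^X[[t]]$. By (2.4),
$$\mathfrak m^4=t^4\overline R,\qquad \mathfrak m^3=A_3t^3+t^4\overline R .$$
So $R$ is a reduced curve singularity with normalization $\overline R$, and part (2) holds. The $y_v$ are linearly independent, so $I\subset\mathfrak n^2$ and $R$ has embedding dimension $n$.

By Lemma 3.2, $y_aw_b+y_bw_a\in A_3$ for all $a,b$. Therefore
$$\text{the coefficient of }t^3\text{ in every element of }R\text{ lies in }A_3. \tag{3.1}$$

It follows that *every $h\in P_j$ with $j\ge2$ that vanishes at all $p_G$, $G\in X$, lifts.* Indeed, $\varphi(h)\in t^{j+1}\overline R$. This element lies in $\mathfrak m^{j+1}$, by (2.4) if $j\ge3$ and by (3.1) if $j=2$. In particular (2.5) holds.

### Proof of (1)

Let $\varphi^*:\Omega\to\overline R\,dt$ be the pullback map. It kills $M$, and we show that its kernel is exactly $M$.

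Let $\eta=\eta_1+\eta_2+\cdots$, with $\eta_j\in\Omega_j$, satisfy $\varphi^*\eta=0$. We remove the terms $\eta_j$ one at a time by subtracting elements of $M$.

*Degree 1.* If $\eta_1=\sum c_v\,dx_v$, the constant coefficient of $\varphi^*\eta$ is $\sum c_vy_v$. Hence $\eta_1=0$.

*Degree 2.* Write
$$\eta_2=dQ+\sum_{a<b}c_{ab}(x_a\,dx_b-x_b\,dx_a),\qquad Q\in P_2 .$$
Direct calculation gives
$$\varphi^*(x_a\,dx_b-x_b\,dx_a)=(y_aw_b-y_bw_a)\,t^2dt. \tag{3.2}$$
The coefficient of $t\,dt$ in $\varphi^*\eta$ is therefore the function $G\mapsto2Q(p_G)$. So $Q$ vanishes at all $p_G$, and it lifts.

Now take the coefficient of $t^2dt$ modulo $A_3$. The contribution of $\eta_3$ lies in $A_3$, and so does that of $dQ$, by (3.1). What remains is $2\sum c_{ab}\,y_{W_{ab}}$. Hence all $c_{ab}$ vanish, and $\eta_2=dQ\in M+\Omega_{\ge3}$.

*Degree $j\ge3$.* Suppose that $\eta\in\Omega_{\ge j}$. For each subspace $F$ with $\dim F\le j$, choose a form $e_F=x_{v_1}\cdots x_{v_{j-1}}dx_{v_j}$ with $\langle v_1,\dots,v_j\rangle=F$. By Lemma 2.1 and (2.5), its class modulo $M+\Omega_{\ge j+1}$ is independent of the choice. So we may assume $\eta_j=\sum_Fc_Fe_F$.

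The coefficient of $t^{j-1}dt$ in $\varphi^*\eta$ is $\sum c_Fy_F$. Thus $c_F=0$ for $F\in X$. It remains to show that $e_F\in M+\Omega_{\ge j+1}$ for $F\notin X$.

Such an $F$ contains a $4$-dimensional subspace $F'\notin X$. This is clear if $\dim F=4$. If $\dim F\geq5$, then $F$ contains two $4$-dimensional subspaces meeting in dimension $3$, and at most one of them lies in $X$.

Let $h$ be the product of the four variables indexed by a basis of $F'$. It vanishes at all $p_G$, so it lifts. If $j=4$, then $F=F'$ and $4e_F\equiv dh\pmod N$ by (2.2). If $j\ge5$, we may choose $e_F\in h\Omega$. In both cases $e_F\in M+\Omega_{\ge j+1}$.

We conclude that $\eta\in\bigcap_j(M+\Omega_{\ge j})=M$. So $\Omega_R=\Omega/M$ embeds in $\overline R\,dt$, which is a torsion-free $R$-module. ∎

### Proof of (3)

Since $\mathfrak m^4=t^4\overline R$, the algebra $A$ embeds in $B=\overline R/t^4\overline R$. We have
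$$\Omega_B=(\overline R/t^3\overline R)\,dt,\qquad \Omega_A=\Omega/(M+\Omega_{\ge5}+d\mathfrak n^4).$$
Suppose $\varphi^*\eta\in t^3\overline R\,dt$. The arguments above in degrees $1$, $2$ and $3$ use only the coefficients of $dt$, $t\,dt$ and $t^2dt$. They therefore give $\eta\in M+\Omega_{\ge4}$. By (2.2) and (2.5), $\Omega_4\subset dP_4+M+\Omega_{\ge5}$. So $\eta$ is zero in $\Omega_A$. ∎

### Proof of (4)

Choose distinct elements $\alpha_G\in k$ for $G\in X$, and put
$$O=\{f\in k[s]:(f(\alpha_G+t))_{G\in X}\in R\}.$$
This is the preimage of $A$ under the surjection $k[s]\to B$ with kernel generated by $\prod_G(s-\alpha_G)^4$. Hence $C=\operatorname{Spec}O$ is an integral curve with normalization $\mathbb A^1$. It is smooth except at the common image of the $\alpha_G$, where its completed local ring is $R$.

The torsion of $\Omega_O$ has finite length and is supported at that point. It therefore embeds in the torsion of the completion $\Omega_R$, which is zero. ∎

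**Remark 3.3.** The ring $R^+=R+t^3\overline R$ lies in $\mathfrak m:\mathfrak m$, and $\dim_kR^+/R=\binom n2$. In characteristic zero, (3.2) shows that the primitives of the forms $x_a\,dx_b-x_b\,dx_a$ give a basis of $R^+/R$.

## 4. Proof of Theorem B(1) and B(3)

From now on $\operatorname{char}k=0$.

### The curve

Let $E=\mathbb F_2^9$, with basis $u_j,a_j,b_j$ for $j\in\mathbb Z/3$. Put
$$W_j=\langle u_{j+1},u_{j+2},a_j,b_j\rangle,\qquad\Sigma=W_1\cup W_2\cup W_3 .$$
Since $W_{j+1}\cap W_{j+2}=\langle u_j\rangle$, we have $|\Sigma|=43$.

Let $\widetilde X$ be the set of all subspaces of the $W_j$. Each $W_j$ has $67$ subspaces, so $|\widetilde X|=196$. Define
$$X=\widetilde X\setminus\{\langle u_1\rangle,\langle u_2\rangle,\langle u_3\rangle\},\qquad p_j=p_{\langle u_j\rangle}.$$

For each $j$ we bend six of the lines, setting $w(G)=\theta_G\,p_j$ with $\theta_G$ as follows.

| $G$ | $\theta_G$ |
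|---|---|
| $\langle a_j\rangle$, $\langle b_j\rangle$, $\langle a_j+b_j\rangle$ | $1$ |
| $\langle u_{j+1}+u_{j+2}\rangle$ | $-1$ |
| $\langle a_j,b_j\rangle$ | $4$ |
| $\langle u_{j+1},u_{j+2}\rangle$ | $-4$ |

These six subspaces lie in $W_j$ and in neither of the other two $W_i$. For all other $G\in X$ put $w(G)=0$.

The curves $\gamma_G(t)=t\,p_G+t^2w(G)$, $G\in X$, are $175$ lines and $18$ parabolas. Let $I\subset P$ be their ideal. We also need the larger ideal
$$I'=\{h\in P:\ h(\gamma_G(t))\in t^4k[[t]]\text{ for all }G\in X\}.$$

### Cubics

Let $(c_0,\dots,c_4)=(64,-8,2,-1,1)$. Every cubic form $h$ satisfies
$$\sum_{G\subset W_j}c_{\dim G}\,h(p_G)=0\qquad(j\in\mathbb Z/3). \tag{4.1}$$
It suffices to check this on the functions $y_F$ with $F\subsetneq W_j$. For $\dim F=3,2,1,0$ the sums are, respectively,
$$-1+1,\qquad 2-3+1,\qquad -8+14-7+1,\qquad 64-120+70-15+1,$$
and all are zero.

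The functions on $\widetilde X$ given by cubics form a subspace of codimension $3$. The three relations (4.1) are independent, so they define this subspace.

In the $j$-th relation, the three omitted points contribute $-8\big(h(p_{j+1})+h(p_{j+2})\big)$. These three expressions are linearly independent in $h(p_1),h(p_2),h(p_3)$. So every function on $X$ extends to a solution of (4.1). That is, $A_3=k^X$.

By (2.4), *every quadric vanishing at all $p_G$, $G\in X$, lifts.* In particular (2.5) holds.

### A linear functional

Write $\partial_p$ for the directional derivative along $p\in k^\Sigma$. Define
$$\Lambda:P\to k,\qquad \Lambda(h)=\partial_{p_1}\partial_{p_2}\partial_{p_3}h_3-\sum_{j}h_4(p_j).$$

**Lemma 4.1.** $\Lambda(\mathfrak nI')=0$.

*Proof.* Let $h\in I'$. The coefficient of $t^3$ in $h(\gamma_G(t))$ vanishes, so
$$h_3(p_G)=-\partial_{p_G}\partial_{w(G)}h_2\qquad(G\in X).$$

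Let $\mathbf e_v$ denote the standard basis of $k^\Sigma$. We have
$$p_{\langle a_j\rangle}+p_{\langle b_j\rangle}+p_{\langle a_j+b_j\rangle}-p_{\langle a_j,b_j\rangle}=2\mathbf e_0,$$
$$p_{\langle u_{j+1},u_{j+2}\rangle}-p_{\langle u_{j+1}+u_{j+2}\rangle}=\mathbf e_{u_{j+1}}+\mathbf e_{u_{j+2}} .$$
Summing over the six subspaces in the table therefore gives
$$\sum_Gc_{\dim G}\,\theta_G\,p_G=-8(p_{j+1}+p_{j+2}).$$
Substituting into (4.1), applied to $h_3$, we get
$$h_3(p_{j+1})+h_3(p_{j+2})=(\partial_{p_{j+1}}+\partial_{p_{j+2}})\,\partial_{p_j}h_2\qquad(j\in\mathbb Z/3).$$
The unique solution of these three equations is
$$h_3(p_j)=\partial_{p_{j+1}}\partial_{p_{j+2}}h_2 .$$

For a linear form $x$, the Leibniz rule now yields
$$\Lambda(xh)=\sum_jx(p_j)\big(\partial_{p_{j+1}}\partial_{p_{j+2}}h_2-h_3(p_j)\big)=0 .$$
Since $\mathfrak nI'=\sum_vx_vI'$, the lemma follows. ∎

### A function critical along the curve

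**Proposition 4.2.** *There is $f\in I$ with $df\in I\Omega$ and $\Lambda(f)=1/4$.*

*Proof.* Put
$$\ell_j=x_{u_j}-x_{u_j+u_{j+1}},\qquad g=\ell_1\ell_2\ell_3 .$$
The value $\ell_i(p_j)$ is $1$ if $i=j$ and $0$ otherwise. So $\partial_{p_1}\partial_{p_2}\partial_{p_3}g=1$.

The products $\ell_i\ell_j$ with $i\ne j$ vanish at every $p_G$, $G\in X$. By cyclic symmetry it suffices to check this for $G\subset W_3$. At such a point $\ell_3=0$ and $\ell_1\ell_2=(x_{u_1}-x_{u_1+u_2})x_{u_2}=q_{u_2,u_1}=0$.

The partial derivatives of $g$ are linear combinations of these products, so they lift. Thus
$$dg\in I\Omega+\Omega_{\ge4}.$$
By (2.3) and (2.5), $\Omega_j\subset dP_j+I\Omega+\Omega_{\ge j+1}$ for all $j\ge4$. Since $I\Omega$ is closed, successive approximation gives $h\in\mathfrak n^4$ with $dg-dh\in I\Omega$.

Put $f=g-h$. Then $df\in I\Omega$, so $f$ is constant along each branch. As $f(0)=0$, we have $f\in I$.

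The element $\sum_vx_v\,\partial f/\partial x_v=3g+4f_4+\cdots$ lies in $\mathfrak nI$. By Lemma 4.1,
$$0=3-4\sum_jf_4(p_j).$$
Hence $\Lambda(f)=1-\sum_jf_4(p_j)=1-\tfrac34=\tfrac14$. ∎

*Proof of B(1).* Each minimal prime $\mathfrak p$ of $I$ is generated by part of a system of formal coordinates. Since $f$ and its partial derivatives lie in $\mathfrak p$, we have $f\in\mathfrak p^2$. Thus $f\in I^{(2)}$. By Lemma 4.1, $f\notin\mathfrak nI$. ∎

Next we replace $f$ by a polynomial. Let $S=k[x_v:v\in\Sigma]$, and let $\mathfrak a\subset S$ be the ideal of the union of the lines and parabolas $\gamma_G$.

**Corollary 4.3.** *There is $f\in\mathfrak a$ whose partial derivatives all lie in $\mathfrak a$, and with $\Lambda(f)\ne0$.*

*Proof.* Each $\gamma_G$ is a closed embedding of $\mathbb A^1$, and $P$ is flat over $S$. So $I=\mathfrak aP$. Let $\mathfrak b$ be the kernel of the $S$-linear map $d:\mathfrak a\to\Omega_S/\mathfrak a\Omega_S$. By flatness, the kernel of $d:I\to\Omega/I\Omega$ is $\mathfrak bP$, which is contained in $\mathfrak b+\mathfrak nI$. Proposition 4.2 and Lemma 4.1 now give $\Lambda(\mathfrak b)\ne0$. ∎

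*Proof of B(3).* Take $f$ from Corollary 4.3. Choose $e>\max(4,\deg f)$ and put $\tilde f=f+\sum_{v\in\Sigma}x_v^e$.

The partial derivatives of $\tilde f$ have top-degree forms $e\,x_v^{e-1}$, so its critical locus is finite. They also lie in $I+\mathfrak n^4\subset I'$. The ideal $I'$ is integrally closed, being an intersection of preimages of ideals of discrete valuation rings. Hence $\overline{\operatorname{Jac}(\tilde f)}\subset I'$.

Since $\Lambda(\tilde f)=\Lambda(f)\ne0$, Lemma 4.1 gives $\tilde f\notin\mathfrak n\cdot\overline{\operatorname{Jac}(\tilde f)}$. ∎

## 5. From a radical ideal to a prime ideal

Keep $f$ and $\mathfrak a$ as in Corollary 4.3, and let $r=|X|=193$. We add variables so that $f$ extends to a function that is critical along an irreducible germ containing all the branches. We then choose a suitable arc in that germ. The first step is modelled on excision for ideals equal to their own square (compare [Wo]), but the proof is self-contained.

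Put
$$T=k[s_G:G\in X],\qquad\rho=\prod_Gs_G,\qquad\xi=\sum_G\gamma_G\big((\rho/s_G)^6\big)\in T^\Sigma .$$
Modulo $s_G^6$ we have $\xi\equiv\gamma_G((\rho/s_G)^6)$. Therefore
$$h(\xi)\in\rho^6T\qquad\text{for all }h\in\mathfrak a. \tag{5.1}$$

**Lemma 5.1.** *There are finitely many new variables $z$, a $k$-algebra map $\psi:k[x,z]\to T$, and $F\in k[x,z]$ such that:*

- *$\psi(x)=\xi$, and $\psi$ sends each new variable into $\rho T$;*
- *$F(x,0)=f$;*
- *$F$ and all its partial derivatives lie in $\ker\psi$.*

*Proof.* At first, adjoin a variable $z_a$ for every $a\in\rho T$, and set $\psi(z_a)=a$. Call the resulting polynomial ring $S'$. Let $\mathcal A=\psi(S')$, which contains $\rho T$, and let $\mathcal K=\ker\psi$.

Let $L=T\otimes_{S'}\Omega_{S'}$, and write $\vartheta(H)=1\otimes dH\in L$. The module $L$ is free over $T$, and the coordinates of $\vartheta(H)$ are the images under $\psi$ of the partial derivatives of $H$. The conormal sequence gives
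$$L/T\vartheta(\mathcal K)=T\otimes_{\mathcal A}\Omega_{\mathcal A}.$$
Let $\beta:L\to\Omega_T$ be the natural map. We claim that
$$\rho^2\ker\beta\subset T\vartheta(\mathcal K). \tag{5.2}$$

To see this, define a $k$-linear map
$$D:T\to T\otimes_{\mathcal A}\Omega_{\mathcal A},\qquad D(b)=\rho\otimes d(\rho b)-\rho b\otimes d\rho .$$
Differentiating the identity $\rho\cdot(\rho bb')=(\rho b)(\rho b')$ in $\mathcal A$ gives $D(bb')=bD(b')+b'D(b)$. So $D$ induces a $T$-linear map $\Omega_T\to T\otimes_{\mathcal A}\Omega_{\mathcal A}$. For $a\in\mathcal A$ we have $D(a)=\rho^2\otimes da$. Hence the composite
$$T\otimes_{\mathcal A}\Omega_{\mathcal A}\to\Omega_T\to T\otimes_{\mathcal A}\Omega_{\mathcal A}$$
is multiplication by $\rho^2$. This proves (5.2).

By (5.1), $\vartheta(f)\in\rho^6L$ and $\psi(f)=\rho^6b$ for some $b\in T$. Put $H=z_{\rho^3}\,z_{\rho^3b}$. Then $\psi(f-H)=0$, and $\vartheta(f-H)=\rho^3\eta$ for some $\eta\in L$.

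We have $\rho^3\beta(\eta)=d\psi(f-H)=0$. Since $\Omega_T$ is free, $\beta(\eta)=0$. By (5.2) we can write
$$\rho^2\eta=\sum_i\lambda_i\,\vartheta(K_i),\qquad \lambda_i\in T,\quad K_i\in\mathcal K .$$
Set
$$F=f-H-\sum_iz_{\rho\lambda_i}K_i .$$
Then $F(x,0)=f$ and $\psi(F)=0$. Moreover, $\vartheta(F)=\rho^3\eta-\sum_i\rho\lambda_i\,\vartheta(K_i)=0$.

Finally, discard the variables $z_a$ that do not occur in $F$. ∎

*Proof of B(2).* The map $\psi$ sends every variable into the ideal $(s)$ generated by the $s_G$. So it extends to $\psi:k[[x,z]]\to k[[s]]$.

Put $e=24(r-1)$. Number the variables of $T$ as $s_0,\dots,s_{r-1}$, and define
$$\pi:k[[s]]\to k[[\tau]],\qquad s_i\mapsto\tau^{\,e^{r+1}+e^i}.$$
By uniqueness of base-$e$ expansions, the monomials of degree less than $e$ go to distinct powers of $\tau$. Their exponents are less than $e^{r+2}$, while all other monomials have exponents greater than $e^{r+2}$. Hence $\ker\pi\subset(s)^e$.

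Let $\mathfrak P=\ker(\pi\psi)$, a prime ideal of $k[[x,z]]$. The series $\psi(x_0)$ has order $6(r-1)<e$, so $\pi\psi(x_0)\neq0$. Thus $k[[\tau]]$ is finite over $k[[x,z]]/\mathfrak P$, and $\mathfrak P$ has dimension one. The prime $\mathfrak q=\mathfrak P\cap k[x,z]$ is the ideal of a polynomially parametrized curve.

The polynomial $F$ and its partial derivatives lie in $\mathfrak q$. For a prime ideal of a polynomial ring over a perfect field, this is equivalent to $F\in\mathfrak q^{(2)}$, by the Zariski–Nagata theorem [DDGHN, §2.1]. Hence also $F\in\mathfrak P^{(2)}$.

We claim that setting $z=0$ maps $\mathfrak P$ into $I'$. Let $K\in\mathfrak P$, so that $\psi(K)\in(s)^e$. Fix $G\in X$. Specialize $s_G$ to $0$, and all the other variables $s_{G'}$ to a single variable $\sigma$. Then $\rho$ goes to $0$ and $\xi$ goes to $\gamma_G(\sigma^{6(r-1)})$. So
$$K\big(\gamma_G(\sigma^{6(r-1)}),0\big)\in\sigma^{24(r-1)}k[[\sigma]].$$
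This says that $K(\gamma_G(t),0)\in t^4k[[t]]$, which proves the claim.

If $F$ belonged to $(x,z)\mathfrak P$, then $f=F(x,0)$ would belong to $\mathfrak nI'$. This contradicts $\Lambda(f)\ne0$. Therefore
$$F\in\mathfrak P^{(2)}\setminus(x,z)\mathfrak P .$$

Let $O=k[x,z]_{(x,z)}$, with maximal ideal $\mathfrak m$. Then also $F\in\mathfrak q^{(2)}O\setminus\mathfrak m\mathfrak qO$. Choose an ideal $\mathfrak q'\supset\mathfrak m\mathfrak qO$ with $\mathfrak qO=\mathfrak q'\oplus kF$. Since $dF\in\mathfrak q\,\Omega_O$, the surjection $O/\mathfrak q'\to O/\mathfrak qO$ is an evolution, and it is not an isomorphism. ∎

## 6. What remains open

The curve in Theorem A(4) is integral, but its singular point has many analytic branches. By Remark 3.3 it is not Gorenstein. So Theorem A does not decide Berger's conjecture for analytically irreducible singularities, the setting of [Ma, HMM, MM], or for Gorenstein singularities. Theorem B(2), in contrast, holds for a complete domain. We have not tried to minimize the number of variables in either theorem.
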